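\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{theor}{Theorem}

\begin{document}

\title{Analytic pro-$p$ completions of hyperbolic $3$-manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For $p\geq5$ we determine the $p$-adic analytic groups which are pro-$p$ completions of residually $p$ fundamental groups of closed hyperbolic $3$-manifolds. They are exactly the open pro-$p$ subgroups of the two forms of $\SL_2$ over $\Q_p$. For $p=2,3$ we realise open subgroups of both forms. The manifolds cover Dehn fillings of the Whitehead link, chosen so that a Galois conjugate of the holonomy is reducible modulo $p$.
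\end{abstract}
\maketitle

\section{Introduction}
This note concerns hyperbolic $3$-manifolds whose fundamental groups embed in very small pro-$p$ completions. Fix a prime $p$. All manifolds are connected and orientable. We say that a closed hyperbolic $3$-manifold $M$ \emph{realises} a pro-$p$ group $G$ if $\pi_1(M)$ injects into its pro-$p$ completion and this completion is isomorphic to $G$. In section \ref{main} we prove:

\begin{theor}
Let $G$ be a $p$-adic analytic pro-$p$ group.
\begin{enumerate}
\item Suppose $p\geq5$. Then $G$ is realised by a closed hyperbolic $3$-manifold if and only if it is torsion free, non-solvable and of dimension $3$. In that case it is realised by infinitely many pairwise incommensurable manifolds.
\item Suppose $p\leq3$, and that $G$ is torsion free, non-solvable and of dimension $3$. Then some open subgroup of $G$ is realised by infinitely many pairwise incommensurable manifolds.
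\end{enumerate}
\end{theor}

The problem goes back to Boston and Ellenberg \cite{BE}. They showed that the arithmetic lattices of Calegari and Dunfield \cite{CD} have analytic pro-$3$ completion, and so obtained hyperbolic rational homology spheres of arbitrarily large injectivity radius. They regard this as a pro-$p$ congruence subgroup property, and ask which lattices in $\SL_2(\C)$ are residually $p$ and have that property. Further examples appear in \cite[\S6]{CD}, and necessary conditions in \cite{Lub,KZ,CE}. To our knowledge the earlier examples were checked one at a time by computer, and it was not known that examples exist for infinitely many primes.

The theorem gives examples for every prime, and for $p\geq5$ it shows that the known necessary conditions on $G$ are sufficient. Thus the pro-$p$ Iwahori subgroup of $\SL_2(\Z_p)$ and all its open subgroups occur. We do not decide exactly which groups occur for $p=2,3$, and we do not classify the lattices realising a given group.

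The proof uses two primes. We put a cone angle $\pi/\ell$ on one component of the Whitehead link, for an auxiliary prime $\ell$, and fill the other component. A congruence modulo a power of $p$ on the filling slope produces a $p$-adic representation which is reducible modulo $p$. This is a $p$-adic version of the familiar deformation of a reducible representation at a root of the Alexander polynomial. Poincar\'e duality and an argument of Stallings \cite{Sta} then identify the pro-$p$ completion of a cyclic cover. The same orbifolds, with slopes $1/b$, were studied experimentally in \cite{CD}.

The main difficulty is to make the $p$-adic representation faithful. We choose the slope so that it is Galois conjugate to the holonomy, which is an irreducibility statement about a Dehn filling polynomial. Results of this kind for cusped fillings of the Whitehead link can be found in \cite{NR,HS,FG}, and general degree bounds conditional on Lehmer's conjecture in \cite{GJ}. For our closed fillings, irreducibility comes from a Newton polygon at $\ell$.

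\section{Completed homology}
We use the following theorems of Lazard \cite{Laz} and Serre \cite{Ser} about a $p$-adic analytic pro-$p$ group $G$. First, $H^i(G,\F_p[[G]])=0$ for $i\neq\dim G$. Secondly, $G$ has finite cohomological dimension if and only if it is torsion free. It is then a Poincar\'e duality group of dimension $\dim G$, whose orientation character is the determinant of the adjoint representation.

\begin{definition}
Let $M$ be a closed $3$-manifold, and let $G$ be the pro-$p$ completion of $\pi_1(M)$. The completed homology of $M$ is
$$\widetilde H_i:=H_i(M,\F_p[[G]])=\varprojlim H_i(M',\F_p),$$
where $M'$ runs over the regular covers of $p$-power degree.
\end{definition}

The next result is known, see \cite{KZ,CE}. We include the duality argument of \cite{CE}.

\begin{proposition}\label{nec}
If $M$ realises an analytic group $G$, then $G$ is torsion free, non-solvable and of dimension $3$.
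\end{proposition}
\begin{proof}
Since $G$ contains a non-abelian free group, its Lie algebra is not solvable, and $\dim G\geq3$. We have $\widetilde H_0=\F_p$, and $\widetilde H_1=0$ because $G$ is the full pro-$p$ completion. For the same reason $G$ and $M$ have the same $H^0$ and $H^1$ with coefficients in $\F_p[[G]]$. Poincar\'e duality on $M$ therefore gives
$$\widetilde H_2=H^1(G,\F_p[[G]])=0,\qquad \widetilde H_3=H^0(G,\F_p[[G]])=0.$$
So the cellular chain complex is a free resolution of $\F_p$ of length $3$. Hence $G$ is torsion free and $\dim G\leq3$.
\end{proof}

To recognise completions we use the following variant of Stallings' theorem \cite{Sta}. It takes the place of the criterion in \cite{BE}.

\begin{lemma}\label{stallings}
Let $H$ be a torsion free, non-solvable analytic pro-$p$ group of dimension $3$. A surjection of pro-$p$ groups $P\to H$ which induces an isomorphism $P^{\mathrm{ab}}\to H^{\mathrm{ab}}$ is an isomorphism.
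\end{lemma}
\begin{proof}
The Lie algebra of $H$ is simple, so $H$ is orientable and $H_2(H,\Z_p)\cong H^1(H,\Z_p)=0$. Let $J$ be the kernel. The exact sequence
$$H_2(H,\Z_p)\to J/[J,P]\to P^{\mathrm{ab}}\to H^{\mathrm{ab}}$$
shows that $J=[J,P]$. As $P$ is pronilpotent, $J=1$.
\end{proof}

We now describe the groups that will receive our lattices. Write $\ord$ for the valuation on $\overline\Q_p$ with $\ord p=1$. For the rest of the paper,
\begin{equation}\label{e}
e=1\ \text{ if }p\geq5,\qquad e\in\{4,5\}\ \text{ if }p\leq3.
\end{equation}
Let $\OO$ be an \'etale quadratic $\Z_p$-algebra with involution $x\mapsto\bar x$, and let $d\in\Z_p$ have valuation $e$. Put
$$R=\OO\oplus\OO\varpi,\qquad \varpi^2=d,\qquad \varpi x=\bar x\varpi\quad(x\in\OO).$$
Then $B=R\otimes\Q_p$ is a quaternion algebra. It is a division algebra exactly when $\OO$ is a domain and $e$ is odd. Let $B^1$ be its group of norm one elements, and set
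$$U=\{x+y\varpi\in B^1: x\in1+d\OO,\ y\in\OO\}.$$

\begin{lemma}\label{local}
\begin{enumerate}
\item $U$ is a torsion free open pro-$p$ subgroup of $B^1$, and $\varphi(x+y\varpi)=y\bmod d$ defines a homomorphism $\varphi:U\to\OO/d$.
\item If $p\geq5$, a closed subgroup $H\subset U$ with $\varphi(H)=\OO/d$ is equal to $U$.
\item If $p\geq5$, every torsion free analytic pro-$p$ group $G$ with the same Lie algebra as $B^1$ is isomorphic to an open subgroup of $U$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The formula
$$(x+y\varpi)(x'+y'\varpi)=(xx'+dy\bar y')+(xy'+y\bar x')\varpi$$
shows that $U$ is a group and that $\varphi$ is a homomorphism. The group $U$ is compact and open in $B^1$, and it is pro-$p$ since it lies in $1+\varpi R$. An element of $B^1$ of order $p$ exists only if $p=2$ or $3$, and then has trace $-2$ or $-1$ respectively. But all traces on $U$ are congruent to $2$ modulo $p^e$.

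(2) Put $U_i=B^1\cap(1+\varpi^iR)$, so that $U_1=U$. Sending an element congruent to $1+y\varpi^i$ modulo $\varpi^{i+1}R$ to $y$ embeds $U_i/U_{i+1}$ in $\OO/p$. For even $i$ the norm condition puts the image inside the line of trace zero elements, and this line is spanned by a unit. In these coordinates the commutator map $U_i/U_{i+1}\times U_1/U_2\to U_{i+1}/U_{i+2}$ is
$$(y,y')\mapsto y\bar y'-\bar yy'\quad(i\text{ odd}),\qquad (y,y')\mapsto2yy'\quad(i\text{ even}).$$
By induction, $H\cap U_i$ maps onto $\OO/p$ for odd $i$ and onto the trace zero line for even $i$. Hence $H=U$.

(3) The adjoint representation $G\to B^\times/\Q_p^\times$ has open image, and its kernel is finite, hence trivial. As $p$ is odd, the image lifts to an open pro-$p$ subgroup of $B^1$. If $B$ is a division algebra, $U$ is the unique Sylow pro-$p$ subgroup of $B^1$. Otherwise $\OO=\Z_p\times\Z_p$. Identifying $\OO$ with the diagonal matrices and $\varpi$ with $\left(\begin{smallmatrix}0&1\\d&0\end{smallmatrix}\right)$ makes $U$ a Sylow pro-$p$ subgroup of $\SL_2(\Z_p)$. Every compact subgroup of $B^1$ is conjugate under $B^\times$ into $\SL_2(\Z_p)$, and the claim follows.
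\end{proof}

\section{Fillings of the Whitehead link}
The Whitehead link group has the two-bridge presentation
$$\langle u,v\mid uw=wu\rangle,\qquad w=(vuv^{-1})u^{-1}(v^{-1}uv).$$
Here $u$ and $v$ are meridians of the two components, and $\lambda=wu^{-1}$ is the longitude belonging to $u$. Fix a prime $\ell$ and put
$$n=2\ell,\qquad \eta=4\cos^2(\pi/n),\qquad\theta=4-\eta,\qquad K=\Q(\eta).$$
The number $\eta$ is a uniformiser at the unique prime of $K$ above $\ell$. Indeed $\eta=2$ if $\ell=2$, and otherwise $\eta=(1-\xi)(1-\xi^{-1})$ for a primitive $\ell$th root of unity $\xi$.

Let $W_n$ be the one-cusped orbifold obtained from $S^3$ by removing the component with meridian $u$ and giving the other component cone angle $2\pi/n$. It is hyperbolic of finite volume, since $n\geq3$ \cite[\S6]{NR}.

\begin{definition}
For coprime positive integers $a,b$, let $W_n(a,b)$ be the filling of $W_n$ along $u^a\lambda^b$. Its orbifold fundamental group is
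$$\Delta=\langle u,v\mid [u,\lambda],\ v^n,\ u^a\lambda^b\rangle.$$
Let $\Gamma$ be the kernel of the map $\Delta\to\Z/n$ given by $u\mapsto0$, $v\mapsto1$.
\end{definition}

We need Thurston's Dehn surgery theorem for orbifolds \cite{Thu,DM}. It says that $W_n(a,b)$ is hyperbolic when $a+b$ is large, with the core of the filling a closed geodesic. As $a+b\to\infty$ the holonomy characters converge to that of $W_n$. Finally, the complex lengths $z_u,z_\lambda$ of $u,\lambda$, taken on the branches tending to $0$, satisfy $az_u+bz_\lambda=\pm2\pi i$.

When $W_n(a,b)$ is hyperbolic, every torsion element of $\Delta$ is conjugate to a power of $v$. So $\Gamma$ is then the fundamental group of a closed hyperbolic $3$-manifold.

\begin{lemma}\label{homology}
The group $\Gamma$ is generated by the elements $u_i=v^iuv^{-i}$, and
$$\Gamma^{\mathrm{ab}}\cong\Z[T^{\pm1}]/\bigl(T^n-1,\ a+b(T+T^{-1}-2)\bigr),$$
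with $u_i$ corresponding to $T^i$.
\end{lemma}
\begin{proof}
The kernel of $\langle u,v\mid v^n\rangle\to\Z/n$ is free on the $u_i$ for $i\in\Z/n$. Put $\lambda_i=u_{i+1}u_i^{-1}u_{i-1}u_i^{-1}$. Then $\Gamma$ is the quotient of this free group by the relators $[u_i,\lambda_i]$ and $u_i^a\lambda_i^b$.
\end{proof}

Next we describe the holonomy. Define
$$F(s,L)=(1+L)^2(1-s^2L)+\eta L(s-1)(1+sL).$$
For a non-zero $t$ which is not a root of unity, put $m=t^b$, $L=t^{-a}$ and
\begin{equation}\label{matrices}
A(t)=\begin{pmatrix}m&0\\0&m^{-1}\end{pmatrix},\qquad
V(t)=\begin{pmatrix}\dfrac{\eta L}{1+L}&1\\[2ex]\dfrac{\eta^2L}{(1+L)^2}-\eta&\dfrac{\eta}{1+L}\end{pmatrix}.
\end{equation}
Note that $\tr V(t)=\det V(t)=\eta$.

\begin{lemma}\label{holonomy}
If $b$ is odd and $a+b$ is large, there is a $t_\infty\in\C^\times$ with $|t_\infty|\neq1$ and $F(t_\infty^{2b},t_\infty^{-a})=0$, such that the holonomy $\Delta\hookrightarrow\PGL_2(\C)$ is conjugate to $u\mapsto A(t_\infty)$, $v\mapsto V(t_\infty)$.
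\end{lemma}
\begin{proof}
The element $u$ is a non-zero power of the core, so it is loxodromic. Represent $u$ and $v$ by $\diag(m,m^{-1})$ and $\left(\begin{smallmatrix}\alpha&\beta\\\gamma&\delta\end{smallmatrix}\right)$ in $\SL_2(\C)$, with $m$ close to $1$. Then $|m|\neq1$ and $(\alpha+\delta)^2=\eta$, and $\beta\gamma\neq0$ by irreducibility.

Put $s=m^2$ and $\epsilon=s-1$. To compute $\lambda$ we may rescale $u$ to $\diag(s,1)$. Then
$$vuv^{-1}=1+\epsilon\binom{\alpha}{\gamma}(\delta,\,-\beta),\qquad v^{-1}uv=1+\epsilon\binom{\delta}{-\gamma}(\alpha,\,\beta),$$
and so
$$w_{12}=\epsilon\beta\bigl(\delta/s-\alpha+\epsilon\alpha(\delta^2/s+\beta\gamma)\bigr),\qquad
w_{22}=1-2\epsilon\beta\gamma+\epsilon^2\beta\gamma(\delta^2/s+\beta\gamma).$$
Since $w$ commutes with $u$, it is diagonal. Using $\beta\gamma=\alpha\delta-1$, the equation $w_{12}=0$ becomes
\begin{equation}\label{star}
\epsilon\alpha\delta(s\alpha+\delta)=s^2\alpha-\delta.
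\end{equation}
If one of $\alpha,\delta$ vanished then so would the other, which is impossible as $\eta\neq0$. Equation \eqref{star} also gives $\epsilon\beta\gamma(s\alpha+\delta)=s(\alpha-\delta)$. Substituting $w_{12}=0$ into $w_{22}$, we find
$$w_{22}=1-\frac{\epsilon\beta\gamma(s\alpha+\delta)}{s\alpha}=\frac\delta\alpha.$$
Therefore $\lambda=\diag(L,L^{-1})$ with $L=\alpha/\delta$. We have $\alpha\delta=\eta L/(1+L)^2$, so dividing \eqref{star} by $\delta$ gives $F(s,L)=0$.

As $a+b\to\infty$, the quantity
$$2-\tr[u,v]=(m-m^{-1})^2\Bigl(\frac{\eta L}{(1+L)^2}-1\Bigr)$$
has a non-zero limit, because the holonomy of $W_n$ is irreducible. Since $m\to1$, this forces $L\to-1$. Hence $m=\exp(z_u/2)$ and $L=-\exp(z_\lambda/2)$, and $m^aL^b=(-1)^{b+1}=1$. As $a$ and $b$ are coprime, $m=t_\infty^b$ and $L=t_\infty^{-a}$ for some $t_\infty$. Multiplying $v$ by the scalar $\alpha+\delta$ and conjugating by a diagonal matrix turns $v$ into $V(t_\infty)$.
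\end{proof}

We now restrict the slopes. Fix a positive integer $a$ such that
\begin{equation}\label{a}
a\equiv4\bmod8\ \text{ if }\ell=2,\qquad a\equiv3\bmod8\ \text{ and }\ \ell\nmid a\ \text{ if }\ell>2.
\end{equation}
For large even $k$, put
\begin{equation}\label{b}
N=\ell^k,\qquad b=(a+N)/4.
\end{equation}
Then $b$ is an odd integer, prime to $a$ and to $\ell$. The polynomial
$$f_k(t):=-t^{2a}F(t^{2b},t^{-a})=(t^a+1)^2(t^N-1)-\eta\,(t^{2b}-1)(t^{2b}+t^a)$$
lies in $\Z[\eta][t]$. It is monic of degree $N+2a$, with constant term $-1$.

\begin{proposition}\label{irred}
For all large even $k$, the roots of $f_k$ which are not roots of unity are conjugate to one another over $K$, and have degree at least $N-4$ over $K$.
\end{proposition}
\begin{proof}
Let $\nu$ be the valuation of $K$ above $\ell$, with $\nu(\eta)=1$, and write $f_k(1+x)=\sum c_jx^j$. The reduction of $f_k$ at $\nu$ is $(t^a+1)^2(t-1)^N$. So the least index $N'$ with $\nu(c_{N'})=0$ satisfies $N'\geq N$.

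Let $i$ be the order of vanishing of $(t^{2b}-1)(t^{2b}+t^a)$ at $t=1$ modulo $\ell$. If $\ell$ is odd then $i=1$. If $\ell=2$ then $2b$ and $2b-a$ are both twice an odd number, so $i=4$. For large $k$ the binomial coefficients $\binom Nj$ with $1\leq j\leq4$ are divisible by $\ell^2$. Hence
$$\nu(c_j)\geq2\quad(j<i),\qquad\nu(c_i)=1,\qquad\nu(c_j)\geq1\quad(j<N').$$
The segment from $(i,1)$ to $(N',0)$ is therefore an edge of the Newton polygon. It has height one, so it corresponds to an irreducible factor of degree $N'-i\geq N-4$ over the completion $K_\nu$. Thus $f_k=g_kg_k'$ over $K$, with $g_k$ irreducible of degree at least $N-4$ and $\deg g_k'\leq2a+4$.

It remains to see that the roots of $g'_k$ are roots of unity when $k$ is large. The coefficients of $f_k$ are bounded independently of $k$ under every embedding of $K$ in $\C$. So the roots of all the $g'_k$ are algebraic integers of bounded degree with bounded conjugates, and they form a finite set.

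Let $t$ be a member of this set which is not a root of unity. The polynomial $F(s,t^{-a})$ has degree at most $2$ in $s$, and it does not vanish at $s=1$. The numbers $t^{2b}$ are distinct for distinct $k$. Hence $t$ is a root of at most two of the $f_k$.
\end{proof}

\section{Analytic completions}\label{main}
Fix $p$ and a quaternion algebra $B$ over $\Q_p$. We choose $\ell$, an embedding $K\hookrightarrow\Q_p$, and $e$ as in \eqref{e}, as follows.

\begin{itemize}
\item Suppose $p\geq5$. Let $\ell$ be a prime factor of $(p-1)/2$ if $B$ is split, and of $(p+1)/2$ otherwise. Each primitive $n$th root of unity $\chi\in\overline\Q_p$ gives an embedding $K\hookrightarrow\Q_p$, with $\theta\mapsto2-\chi-\chi^{-1}$. Choose one for which $\theta+1$ is a unit. This is automatic for $\ell=2,3$, where $\theta=2,1$. For $\ell\geq5$ it is possible because $\theta$ takes at least two values modulo $p$.
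\item If $p=3$ take $\ell=2$, so that $\eta=\theta=2$. If $p=2$ take $\ell=3$, so that $\eta=3$ and $\theta=1$. In both cases take $e=4$ if $B$ is split and $e=5$ otherwise.
\end{itemize}

In all cases $\ell\neq p$ and $\eta,\theta\in\Z_p^\times$. The algebra
$$\OO=\Z_p[\zeta]/\bigl(\zeta^2-(\eta-2)\zeta+1\bigr)$$
has discriminant $-\eta\theta$, so it is \'etale. It is split exactly when $n\mid p-1$. Hence, for any $d$ of valuation $e$, the quaternion algebra built from $\OO$ and $d$ in section 2 is isomorphic to $B$.

Choose $a>0$ satisfying \eqref{a} and $\ord(a\eta-\theta)=e+\ord4$. This is possible by the Chinese remainder theorem, since for $p=2$ the last condition already implies $a\equiv3\bmod8$. Let $k$ run over the large even integers with $\ell^k\equiv1\bmod p^{e+3}$, and define $b$ by \eqref{b}. If $p$ is odd then $4b\equiv a+1\equiv4/\eta\bmod p$, and $b$ is always odd. Also $4(a-b\theta)=a\eta-\theta\ell^k$. So, with $r=a/b$, we have
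\begin{equation}\label{congruence}
b\in\Z_p^\times,\qquad\ord(r-\theta)=e.
\end{equation}

\begin{lemma}\label{root}
The polynomial $f_k$ has a root $t_p\in\overline\Q_p$ with $t_p+t_p^{-1}\in\Z_p$ and $\ord(t_p-1)=e/2$. It is not a root of unity.
\end{lemma}
\begin{proof}
Put $s=t^{2b}$ and $L=t^{-a}$. The Laurent polynomial $\Phi(t)=(1+L)F(s,L)/(sL^2)$ changes sign under $t\mapsto t^{-1}$. Therefore
$$\Phi(t)=(t-t^{-1})\,h(t+t^{-1}-2)$$
for some $h\in\Z[\eta][X]$. To find the first two coefficients of $h$, substitute the formal series $t=\exp(z/b)$. Then
\begin{align*}
\frac{\Phi}{2\cosh(rz/2)}&=-8\cosh^2\frac{rz}2\,\sinh\frac{(4-r)z}2+4\eta\sinh z\,\cosh\frac{(2-r)z}2\\
&=4(r-\theta)z+C(r)z^3+\cdots,
\end{align*}
where
$$C(r)=-(4-r)r^2-\frac{(4-r)^3}6+\eta\Bigl(\frac23+\frac{(2-r)^2}2\Bigr),\qquad C(\theta)=-\frac23\eta\theta(\theta+1).$$
It follows that
$$h(0)=4b(r-\theta),\qquad h'(0)=b^3C(r)+\tfrac16b(r-\theta)(3a^2-4).$$
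By \eqref{congruence}, $\ord h(0)=e+\ord4$ and $h'(0)\equiv b^3C(\theta)$ modulo $\frac16p^e\Z_p$. Now $C(\theta)$ is a unit if $p\geq5$, equals $-8$ if $p=3$, and equals $-4$ if $p=2$. In view of \eqref{e}, we get $\ord h'(0)=\ord4$ in every case.

Thus $\ord h(0)>2\ord h'(0)$, and Hensel's lemma gives a root $X_0\in\Z_p$ of $h$ with $\ord X_0=e$. Let $t_p$ satisfy $(t_p-1)^2=X_0t_p$. Then $\ord(t_p-1)=e/2>1/(p-1)$, so $t_p$ is not a root of unity. In particular $1+t_p^{-a}\neq0$, and so $f_k(t_p)=0$.
\end{proof}

\begin{proposition}\label{embed}
For large $k$ as above, there are $d\in\Z_p$ of valuation $e$, an element $x\in1+d\OO$, and an injective homomorphism $\Gamma\to U$ sending $u_i$ to $x+\zeta^i\varpi$.
\end{proposition}
\begin{proof}
By Proposition \ref{irred}, our embedding of $K$ extends to an embedding $K(t_\infty)\hookrightarrow\overline\Q_p$ taking $t_\infty$ to $t_p$. Apply it to the matrices of Lemma \ref{holonomy}. We obtain a \emph{faithful} representation $\Delta\to\PGL_2(\overline\Q_p)$, with $u\mapsto A=A(t_p)$ and $v\mapsto V=V(t_p)$.

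Since $V^2-\eta V+\eta=0$, we can identify $\Z_p[V]$ with $\OO$ by $V=1+\zeta$. With $m=t_p^b$ and $L=t_p^{-a}$, equation \eqref{matrices} gives
$$\tr(A-1)=\frac{(m-1)^2}m,\qquad\tr\bigl((A-1)V\bigr)=\frac{\eta(m-1)(mL-1)}{m(1+L)}.$$
Both expressions are invariant under $t_p\mapsto t_p^{-1}$, so both lie in $\Q_p$. The first has valuation exactly $e$, because $b$ is a unit. The second has valuation at least $e$. This is clear for odd $p$. For $p=2$ we have $\ord(1+L)=1$, while $\ord(mL-1)\geq e/2+1$ because $b-a$ is even.

Write $A=x+\varpi$, where $x\in\overline\Q_p[V]$ and $\varpi$ is orthogonal to $\overline\Q_p[V]$ under the trace form. Then $\varpi y=\bar y\varpi$ for $y\in\OO$, and $d:=\varpi^2$ is a scalar. The trace form on $\OO$ is perfect, so the two estimates show that $x\in1+p^e\OO$. From $\det A=1$ we get
$$d=x\bar x-1=\tr(A-1)+(x-1)(\bar x-1),$$
which lies in $\Z_p$ and has valuation $e$.

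Finally $V/\bar V=\zeta$, so $V^iAV^{-i}=x+\zeta^i\varpi\in U$. These matrices represent the generators $u_i$ of $\Gamma$. As $-1\notin U$, the group $U$ injects into $\PGL_2(\overline\Q_p)$, and the result follows.
\end{proof}

We now regard $\Gamma$ as a subgroup of $U$, and write $H$ for its closure.

\begin{theorem}\label{completion}
The group $H$ is open in $U$, and it is the pro-$p$ completion of $\Gamma$. If $p\geq5$ then $H=U$.
\end{theorem}
\begin{proof}
Since $\Gamma$ contains a non-abelian free group, the Lie algebra of $H$ is not solvable, so $H$ is open. We have $\varphi(u_i)=\zeta^i$, so $\varphi(H)=\OO/d$. If $p\geq5$, Lemma \ref{local} gives $H=U$. By Lemma \ref{stallings}, it remains to show that the surjection
\begin{equation}\label{ab}
\Gamma^{\mathrm{ab}}\otimes\Z_p\to H^{\mathrm{ab}}
\end{equation}
is injective. By Lemma \ref{homology}, the source has order $p^\mu$, where
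$$\mu=\sum_{\chi^n=1}\ord\bigl(r-(2-\chi-\chi^{-1})\bigr).$$

Suppose $p$ is odd. Then the $n$th roots of unity have distinct reductions. By \eqref{congruence}, the two roots with $2-\chi-\chi^{-1}=\theta$ contribute $e$ each, and the others contribute $0$. So $\mu=2e$. Since $H^{\mathrm{ab}}$ maps onto $\OO/d$, which has order $p^{2e}$, the map \eqref{ab} is injective.

Suppose $p=2$, so that $n=6$. The two primitive cube roots of unity now contribute a further $\ord(r-3)=1$ each, and $\mu=2e+2$. The source of \eqref{ab} is a quotient of $S=\Z_2[T]/(T^2+(r-2)T+1)$, which is the unramified quadratic extension of $\Z_2$. It is therefore $S/2^{e+1}$. In particular $u_0$ and $u_1$ generate $H$ topologically. The kernel of \eqref{ab} is an ideal, because $V$ normalises $H$. So it is enough to prove that $u_0^{2^e}\notin[H,H]$.

The subgroup $\ker\varphi=U\cap(1+dR)$ contains $[H,H]$. Define a homomorphism
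$$\psi:\ker\varphi\to R/2R,\qquad\psi(g)=(g-1)/d.$$
The norm condition shows that the $\OO/2$-component of $\psi(g)$ has trace zero, so $\psi(g)\in\F_2+(\OO/2)\varpi$. This is a commutative ring, since $\varpi^2=0$ in $R/2R$, and it contains the image of $U$. Hence $\psi$ is invariant under conjugation by $U$. As $[H,H]$ is the closed normal subgroup generated by $c=[u_0,u_1]$, we get $\psi([H,H])=\{0,\psi(c)\}$. The identity
$$u_0u_1-u_1u_0=(\bar\zeta-\zeta)d+(x-\bar x)(\zeta-1)\varpi$$
shows that $\psi(c)$ is a unit of $R/2R$.

On the other hand $(u_0-1)^2=(\tr u_0-2)u_0\in dR$. The binomial theorem then gives
$$u_0^{2^e}\equiv1+2^e(u_0-1)\equiv1+2^e\varpi\pmod{2dR}.$$
So $\psi(u_0^{2^e})=\varpi$, which is neither zero nor a unit. Thus $u_0^{2^e}\notin[H,H]$.
\end{proof}

The theorem of the introduction follows.

\begin{theorem}\label{final}
Let $G$ be a $p$-adic analytic pro-$p$ group.
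\begin{enumerate}
\item Suppose $p\geq5$. Then $G$ is realised by a closed hyperbolic $3$-manifold if and only if it is torsion free, non-solvable and of dimension $3$. In that case it is realised by infinitely many pairwise incommensurable manifolds.
\item Suppose $p\leq3$, and that $G$ is torsion free, non-solvable and of dimension $3$. Then some open subgroup of $G$ is realised by infinitely many pairwise incommensurable manifolds.
\end{enumerate}
\end{theorem}
\begin{proof}
Necessity is Proposition \ref{nec}. Conversely, let $G$ be torsion free, non-solvable and of dimension $3$. Its Lie algebra is that of $B^1$ for a quaternion algebra $B$ over $\Q_p$. Carry out the construction above for this $B$, and write $\Gamma_k\subset H_k$ for the groups obtained from $k$. If $H'\subset H_k$ is open, then $\Gamma_k\cap H'$ has pro-$p$ completion $H'$. So $H'$ is realised by a finite cover of $W_n(a,b)$.

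If $p\geq5$, then $G$ is isomorphic to an open subgroup of every $H_k$, by Theorem \ref{completion} and Lemma \ref{local}(3).

If $p\leq3$, we need one open subgroup of $G$ that works for infinitely many $k$. Let $(x_k,d_k)$ be the data given by Proposition \ref{embed}. After passing to a subsequence they converge to a pair $(x,d)$ with $\ord d=e$. We may then write $d_k=y_k^2d$ with $y_k\to1$ in $\Z_p$. This places all the $H_k$ in the group $U$ attached to $d$, with generators $x_k+y_k\zeta^i\varpi$ converging to $x+\zeta^i\varpi$.

Let $H_\infty$ be the closed subgroup generated by these limits. They have infinite order and are semisimple. The first two have no common eigenvector, since their additive commutator $(\bar\zeta-\zeta)d+(x-\bar x)(\zeta-1)\varpi$ is $d$ times a unit of $R$. So their logarithms generate the Lie algebra of $B^1$, and $H_\infty$ is open. Its Frattini subgroup is then open too, whence $H_k=H_\infty$ for all large $k$ in the subsequence. Since $G$ and $H_\infty$ have the same Lie algebra, they have isomorphic open subgroups.

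It remains to distinguish commensurability classes. The invariant trace field is a commensurability invariant \cite{NR}, and that of $\Gamma_k$ contains $\tr\lambda^2=t_\infty^{2a}+t_\infty^{-2a}$. By Proposition \ref{irred} its degree is at least $(\ell^k-4)/4a$, which tends to infinity with $k$.
\end{proof}

In particular, towers like the $3$-adic tower of \cite{CD,BE} exist at all primes.

\begin{corollary}
For every prime $p$ there is a tower $M_0\leftarrow M_1\leftarrow\cdots$ of closed hyperbolic rational homology $3$-spheres, with injectivity radius tending to infinity, such that $M_j\to M_0$ is regular of degree $p^{3j}$ and $\dim H_1(M_j,\F_p)=3$ for all $j$.
\end{corollary}
\begin{proof}
By Theorem \ref{final}, after passing to a finite cover, some manifold $M_0$ realises a uniform group $G$ of dimension $3$ with simple Lie algebra. Let $M_j$ be the cover corresponding to $G^{p^j}$. Then $H_1(M_j,\Z_p)$ is the abelianisation of $G^{p^j}$, which is finite and needs exactly three generators. The groups $\pi_1(M_j)$ are normal in $\pi_1(M_0)$ and have trivial intersection, so the injectivity radius tends to infinity.
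\end{proof}

\end{document}
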